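\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Lump type solutions of the KP-I equation]{Classification, nondegeneracy and Morse index of lump type solutions of the KP-I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all traveling waves of the KP-I equation which tend to zero at infinity, without assuming any rate of decay. They form a disjoint union of copies of $\C^k$, $k\geq0$, and their tau functions are explicit Gram determinants of degree $k(k+1)$. More generally, we classify the bounded waves whose upper limit at infinity is less than $1/6$, and this constant cannot be increased. For every $k$ there is exactly one even solution. Every solution in the $k$-th family is nondegenerate and has Morse index $k^2$. These results strengthen the rationality theorem of Liu-Wei-Yang and prove the classification and uniqueness statements which they conjectured.
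\end{abstract}
\maketitle

\section{Introduction}

The KP-I equation
\[
\partial_x\left(\partial_T\mathcal U+\partial_x^3\mathcal U+3\partial_x(\mathcal U^2)\right)-\partial_y^2\mathcal U=0
\]
goes back to Kadomtsev and Petviashvili \cite{KP}. It is an integrable model for weakly transverse long waves, and it has traveling waves which are localized in every direction. The profile of a wave $\mathcal U=u(x-T,y)$ solves the elliptic Boussinesq equation
\begin{equation}\label{B}
\partial_x^2\left(\partial_x^2u+3u^2-u\right)-\partial_y^2u=0\quad\text{in }\R^2.
\end{equation}
The substitution $u=2\partial_x^2\ln\tau$ leads to Hirota's bilinear equation
\begin{equation}\label{bil}
\left(\mathfrak D_x^4-\mathfrak D_x^2-\mathfrak D_y^2\right)\tau\cdot\tau=0.
\end{equation}

The simplest localized solution is the lump $U=2\partial_x^2\ln(x^2+y^2+3)$ of \cite{MZ}. Solutions whose tau functions are polynomials of degree $k(k+1)$ were found in \cite{PS,GPS}, and in Gram determinant form in \cite{YY}. Liu and Wei \cite{LW} proved that $U$ is nondegenerate and has Morse index one. Liu, Wei and Yang \cite{LWY2} carried out the spectral analysis in degree $6$.

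The work closest to ours is \cite{LWY}. Its main theorem says that a real solution of \eqref{B} which decays like a power of $x^2+y^2$ has a polynomial tau function of degree $k(k+1)$. It is also shown there, by computer, that the even polynomial solution of \eqref{bil} is unique when $k(k+1)/2\leq300$. Four questions are left open in that paper: to remove the decay rate, to show that the known families contain all solutions, to prove uniqueness of the even solution for all $k$, and to compute the Morse indices. We answer all four.

\medskip

To state the results, put
\[
\kappa=\frac1{2\sqrt3},\quad t=i\sqrt3\,y,\quad E(\lambda)=e^{\lambda x+\lambda^2t},\quad\lambda(s)=\frac1{\sqrt3}\sin\Big(2s+\frac\pi6\Big).
\]
For $k\geq0$ and $a\in\C^k$, let $a(s)=\sum_{j=1}^ka_js^{2j-1}$ and
\[
\Gamma(s)=\tan^k\Big(s+\frac\pi6\Big)\cos^{1/2}\Big(2s+\frac\pi6\Big)e^{a(s)}.
\]
Let $f_j(x,y)$ be the coefficient of $s^{2j-1}$ in the Taylor series of $\Gamma(s)E(\lambda(s))$. Define
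\begin{equation}\label{tau}
\tau_{k,a}=e^{-2k\kappa x}\det\Big(\int_{-\infty}^xf_j\bar f_l\,dx\Big)_{1\leq j,l\leq k},\qquad u_{k,a}=2\partial_x^2\ln\tau_{k,a}.
\end{equation}
Thus $u_{0}=0$ and $u_{1,0}=U$. Up to the choice of parameters, these are the determinants of \cite{YY}. Our first result is the following.

\begin{theorem}\label{T1}
Let $u$ be a bounded real distributional solution of \eqref{B} with
\begin{equation}\label{hyp}
\limsup_{x^2+y^2\to\infty}u(x,y)<\frac16.
\end{equation}
Then there are unique $c<1/6$, $k\geq0$ and $a\in\C^k$ such that
\[
u(x,y)=c+b\,u_{k,a}(\sqrt b\,x,by),\qquad b=1-6c.
\]
Conversely, $\tau_{k,a}$ is a positive polynomial of degree $k(k+1)$ and each of these functions solves \eqref{B}. In particular, the solutions tending to zero at infinity are exactly the $u_{k,a}$.
\end{theorem}

The constant $1/6$ cannot be increased. Indeed, the line soliton $c+\frac b2\operatorname{sech}^2(\sqrt b\,x/2)$ has maximum $\frac16+\frac b3$, and $b>0$ is arbitrary. We do not treat the case of equality in \eqref{hyp}.

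\begin{theorem}\label{T2}
We have $u_{k,a}(-x,-y)=u_{k,-a}(x,y)$ and $u_{k,a}(x,-y)=u_{k,\bar a}(x,y)$. Every real polynomial solution of \eqref{bil} is a constant multiple of some $\tau_{k,a}$. For every $k$, the multiples of $\tau_{k,0}$ are the only ones of degree $k(k+1)$ which are even in $x$ and in $y$.
\end{theorem}

The Morse index of $u$ is the number of negative directions of the form
\[
Q_u(g)=\int_{\R^2}\left(g_{xx}^2+g_x^2+g_y^2-6ug_x^2\right)
\]
on the real Hilbert space $\mathcal E=\{g:g_x,g_y,g_{xx}\in L^2\}/\R$. With $\phi=g_x$, this is the form of the operator $-\partial_x^2+1-6u+\partial_x^{-2}\partial_y^2$.

\begin{theorem}\label{T3}
Let $u=u_{k,a}$.

(i) The bounded solutions of
\begin{equation}\label{lin}
\partial_x^2\left(\partial_x^2\phi+6u\phi-\phi\right)-\partial_y^2\phi=0
\end{equation}
which tend to zero at infinity form a space of dimension $2k$. A basis is given by the derivatives of $u_{k,a}$ with respect to $\re a_j$ and $\operatorname{Im}a_j$.

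(ii) The Morse index of $u$ is $k^2$.
\end{theorem}

For $k=2$ this gives the index $4$, which is the value attributed to \cite{LWY2} in \cite{CGL} (a preprint version of \cite{LWY2} states $3$). We know of no earlier formula for general $k$.

\medskip

Let us describe the proofs, which do not use the main theorem of \cite{LWY}. A hole-filling argument yields a decay rate. We then solve the Lax equations by the method of Beals-Coifman \cite{BC} on lines far from the origin, where the potential is small. Such lines are also exploited in \cite{LWY}. Here we use lines of all directions, which removes the jump contours and shows directly that the wave function is rational in the spectral parameter. Its poles are described by local conditions in the manner of Wilson \cite{W}, and these conditions contain exactly the parameters $(k,a)$. Nondegeneracy follows from the same construction over the dual numbers, together with a leading order analysis in the spirit of Airault-McKean-Moser \cite{AMM}. As in \cite{LW,LWY2}, nondegeneracy lets us compute the Morse index in a limit. In this limit the solution splits into lumps located at the zeros of an Adler-Moser polynomial, a phenomenon described in \cite{GPS2,YY2}.

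Section 2 treats the family $u_{k,a}$. Section 3 contains the decay estimate and the direct scattering problem. Theorems \ref{T1} and \ref{T2} are proved in Section 4, and the two parts of Theorem \ref{T3} in Sections 5 and 6.

\section{The family of lump type solutions}

We write $z=x+iy$, $r=|z|$, $\partial=\partial_x$, $\partial_t=(i\sqrt3)^{-1}\partial_y$, and
\[
H=\partial_t-\partial^2,\quad\omega(\lambda)=\lambda^3-\frac\lambda4,\quad S=\{\pm\kappa,\pm2\kappa\},\quad N=\frac{k(k+1)}2.
\]
The critical points of $\omega$ are $\pm\kappa$, and $\omega(\pm\kappa)=\omega(\mp2\kappa)$. Note that $\lambda(s)=\kappa+s+O(s^2)$, that $x+2\kappa t=z$, and that $\omega(\lambda(s))=-2\kappa^3\cos6s$ is even in $s$.

Equation \eqref{B} is obtained by eliminating $v$ from the system
\begin{equation}\label{sys}
v_x=u_t,\qquad3v_t=(u-u_{xx}-3u^2)_x.
\end{equation}
This system is equivalent to the Lax equation $[H-u,L]=0$, where
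\[
L=\partial^3+\Big(\frac32u-\frac14\Big)\partial+q,\qquad q=\frac34(u_x+v).
\]
A \emph{normalized wave function} is a function $\psi(x,y,\lambda)$, $\lambda\in\C\setminus S$, such that
\begin{equation}\label{lax}
L\psi=\omega(\lambda)\psi,\qquad H\psi=u\psi,
\end{equation}
and $(\psi,\psi_x,\psi_{xx})/E(\lambda)\to(1,\lambda,\lambda^2)$ as $r\to\infty$.

We identify Laurent series at $\lambda=\kappa$ with series in $s$ through $\lambda=\lambda(s)$, and set
\[
\Lambda_k=\C[[s^2]]+s^{2k}\C[[s]],\qquad\Lambda(k,a)=s^{-k}\lambda'(s)^{-1/2}e^{-a(s)}\Lambda_k.
\]

\begin{lemma}\label{lat}
If $\Lambda(k',a')\subset\Lambda(k,a)$, then $(k',a')=(k,a)$. The annihilator of $\Lambda(k,a)$ for the pairing $\operatorname{Res}_{\lambda=\kappa}FF^*d\lambda$ is $\Lambda(k,-a)$.
\end{lemma}

\begin{proof}
For large $M$ both spaces have codimension $M$ in $s^{-M}\C[[s]]$, so they are equal. The highest order of a pole gives $k=k'$. Then $e^{a(s)-a'(s)}\in\Lambda_k$, which forces $a=a'$. The second statement holds because $\Lambda_k$ is its own annihilator for the pairing given by the coefficient of $s^{2k-1}$ in a product.
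\end{proof}

Write $f_j=P_je^{\kappa x+\kappa^2t}$. Give $x,y$ weight $1$ and $a_l$ weight $2l-1$. Then $P_j$ is a polynomial of weighted degree $2j-1$. Its top part is $\Gamma(0)p_{2j-1}(z)$, where $\sum p_n(z)s^n=e^{sz+a(s)}$. For $I=\{n_1<\dots<n_k\}\subset\{0,\dots,2k-1\}$ let
\[
W_I=\det(\partial^{n_i}P_j),\qquad\langle I\rangle=\sum n_i-\frac{k(k-1)}2.
\]
The weighted degree of $W_I$ is at most $N-\langle I\rangle$. There is one set $I_0$ with $\langle I_0\rangle=0$ and one set $I_1$ with $\langle I_1\rangle=1$, and $W_{I_1}=\partial W_{I_0}$. The top part of $W_{I_0}$ is $\Gamma(0)^k$ times the Adler-Moser polynomial \cite{AM}
\[
\theta(z;a)=\operatorname{Wr}(p_1,p_3,\dots,p_{2k-1}).
\]
This polynomial has degree $N$ in $z$, and its leading coefficient does not depend on $a$.

The entries in \eqref{tau} equal $e^{2\kappa x}\int_0^\infty(P_j\bar P_l)(x-h,y)e^{-2\kappa h}dh$. Taylor's formula in $h$ and the Cauchy-Binet formula give
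\begin{equation}\label{CB}
\tau_{k,a}=\sum_{I,J}c_{IJ}W_I\overline{W_J}.
\end{equation}
Here $(c_{IJ})$ is the matrix of $k\times k$ minors of the Gram matrix of the functions $(-h)^n/n!$ in $L^2(\R_+,e^{-2\kappa h}dh)$, so it is positive definite. The $P_j$ have distinct degrees in $x$, so the $W_I$ have no common zero. Hence $\tau_{k,a}$ is a positive polynomial whose part of highest degree in $(x,y)$ is a multiple of $r^{2N}$.

\begin{proposition}\label{fam}
The pair $u=u_{k,a}$, $v=2\partial\partial_t\ln\tau_{k,a}$ solves \eqref{sys}. It has a normalized wave function $\psi$ such that $\psi/E$ is rational in $x,y,\lambda$, and the Laurent series of $\psi$ at $\kappa$ lies in $\Lambda(k,a)$ for all $(x,y)$. The derivatives of $(\psi,\psi_x,\psi_{xx})/E$ with respect to $a$ tend to zero as $r\to\infty$.
\end{proposition}

\begin{proof}
We use Krichever's uniqueness argument \cite{Kr}. Let $\ell_j(F)$ be the coefficient of $s^{2j-1}$ in $\Gamma(s)F(\lambda(s))$, so that $f_j=\ell_j(E)$. Let $\Omega_l=\int_{-\infty}^x\bar f_lE(\lambda)dx$, continued analytically to $\lambda\neq-\kappa$. The matrix in \eqref{tau} is $(\ell_j(\Omega_l))$.

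Consider the class of functions $F=pE+\sum c_l\Omega_l$ with $\ell_1(F)=\dots=\ell_k(F)=0$. Here $p$ is a polynomial in $\lambda$, and $p,c_l$ depend on $(x,y)$. Since the matrix $(\ell_j(\Omega_l))$ is invertible, each $p$ corresponds to exactly one $F$. The class is stable under $\partial$ and $\partial_t$, because $\partial\Omega_l=\bar f_lE$ and $\partial_t\Omega_l=(\lambda\bar f_l-\partial\bar f_l)E$. It is also stable under multiplication by $\omega$. Indeed, as $\omega(\lambda(s))$ is even, $\ell_j(\omega F)$ is a combination of $\ell_1(F),\dots,\ell_j(F)$. In particular $\omega(\partial)$ preserves the span of the $f_j$, and integration by parts gives $\omega\Omega_l$ the required form.

Let $\Psi=E-\sum\chi_l\Omega_l$ be the element with $p=1$. Then $\Psi=(1+w_1/\lambda+\cdots)E$, where $-w_1=\sum\chi_l\bar f_l=\partial\ln\det(\ell_j(\Omega_l))$. Thus $u=-2\partial w_1$. Comparing polynomial parts, we get $H\Psi=u\Psi$ and $\omega\Psi=L\Psi$, with $L$ as above for some function $q$. The ordinary differential operator $[H-u,L]$ kills $\Psi$ for all $\lambda$, so it is zero. This gives \eqref{sys} with $v=\frac43q-u_x$.

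Let $V$ be the span of the polynomials $h\mapsto P_j(x-h,y)$. The conditions $\ell_j(\Psi)=0$ say that
\[
\frac\Psi E=1-\int_0^\infty\overline{p_V(h)}e^{-(\lambda+\kappa)h}dh,
\]
where $p_V\in V$ satisfies $\int_0^\infty p\,\overline{p_V}e^{-2\kappa h}dh=p(0)$ for all $p\in V$. So $\Psi/E$ is a smooth function of $V$. The Pl\"ucker coordinates of $V$ are the $W_I$. For $I\neq I_0$, the ratio $W_I/W_{I_0}$ and all its derivatives in $x,y,a$ tend to zero as $r\to\infty$. Hence $\Psi/E$ converges, with derivatives, to its value at the space of polynomials of degree less than $k$. That value is rational in $\lambda$ and equals $1$ at infinity. Its only pole is at $-\kappa$, of order at most $k$, and it vanishes to order $k$ at $\kappa$. So it is $(\lambda-\kappa)^k/(\lambda+\kappa)^k$, and
\[
\psi=\Big(\frac{\lambda+\kappa}{\lambda-\kappa}\Big)^k\Psi=\frac{\tan^k(s+\pi/6)}{\tan^ks}\,\Psi
\]
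is normalized. It follows that $q\to0$ at infinity, which together with $v_x=u_t$ identifies $v$. Finally, $\Gamma\Psi\in\Lambda_k$, the function $s/\tan s$ is even, and $\lambda'(s)$ is a multiple of $\cos(2s+\pi/6)$. Hence $\psi\in\Lambda(k,a)$.
\end{proof}

\section{Direct scattering and the rationality of the wave function}

\subsection{Decay at infinity}

Let $K$ and $\tilde K$ be the convolution kernels with symbols
\[
\frac{\xi^2}{\xi^4+\xi^2+\eta^2}\quad\text{and}\quad\frac{\xi\eta}{\xi^4+\xi^2+\eta^2}.
\]
Bounds for $K$ go back to \cite{dBS}, and we derive the ones we need. Split $K=K^0+K^\infty$ and $\tilde K=\tilde K^0+\tilde K^\infty$ by a frequency cutoff $\chi\in C_c^\infty$ which equals $1$ near the origin.

The symbols of $K^0$ and $\tilde K^0$ have derivatives of order $n$ bounded by $C|(\xi,\eta)|^{-n}$. A dyadic decomposition gives $|K^0|+|\tilde K^0|\leq C(1+r)^{-2}$. The symbols of $K^\infty$, $\partial K^\infty$ and $\tilde K^\infty$ have $\partial_\xi^m\partial_\eta^n$ derivatives bounded by $C\varsigma^{-1-m-2n}$, where $\varsigma=(1+\xi^4+\eta^2)^{1/4}$. The piece $\varsigma\sim2^j$ therefore has a kernel bounded by $C_n4^j(1+2^j|x|+4^j|y|)^{-n}$ for every $n$. So these three kernels are integrable against every power of $1+r$. Consequently, if $|f|\leq C(1+r)^{-\gamma}$, then
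\begin{equation}\label{conv}
|K*f|+|\tilde K*f|\leq\begin{cases}C(1+r)^{-\gamma}\ln(2+r),&0<\gamma\leq2,\\C(1+r)^{-2},&\gamma>2.\end{cases}
\end{equation}

Let $\A$ be either $\C$ or the ring of dual numbers $\C[\varepsilon]/(\varepsilon^2)$. We call a smooth $\A$-valued solution $(u,v)$ of \eqref{sys} \emph{admissible} if $u$, $v$ and all their derivatives are $O((1+r)^{-2})$. Note that $u$ determines $v$.

\begin{proposition}\label{decay}
(i) Under the assumptions of Theorem \ref{T1}, $u$ tends to a constant $c<1/6$ at infinity. If $c=0$, then $(u,v)$ is admissible for some $v$, which is purely imaginary.

(ii) If $c=0$ and $\phi$ is a bounded solution of \eqref{lin} tending to zero, then $(u+\varepsilon\phi,v+\varepsilon\dot v)$ is admissible for some $\dot v$.
\end{proposition}

\begin{proof}
We have $u=\chi(D)u+3K^\infty*u^2$. Differentiating in $x$ and placing one derivative on $K^\infty$, we see inductively that all $\partial^nu$ are bounded. The equation and interpolation then bound all derivatives. The same argument works with a weight $(1+r)^\gamma$, and it also applies to $\phi$.

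For $\varrho\in C_c^\infty$ and $c\in\R$, put $\tilde u=u-c$ and multiply \eqref{B} by $\varrho\tilde u$. This gives
\begin{multline}\label{cac}
\int\varrho\left(u_{xx}^2+(1-6u)u_x^2+u_y^2\right)\\=\int\Big(2\varrho_{xx}u_x^2-\frac12\varrho_{xxxx}\tilde u^2-(1-6u)\tilde u\varrho_xu_x-\tilde u\varrho_yu_y\Big).
\end{multline}
By \eqref{hyp}, $1-6u$ has a positive lower bound outside a disc. Take $\varrho=\varrho_0(z/R)$, where $0\leq\varrho_0\leq1$, $\varrho_0=1$ for $r\leq1$ and $\varrho_0=0$ for $r\geq2$. After one integration by parts, the last two terms are bounded by $C\int|\nabla^2\varrho|$. So the right hand side is bounded in $R$, and $\nabla u\in L^2$.

Let $J(R)=\int_{r>R}|\nabla u|^2$. For large $R$, take $\varrho=(1-\varrho_0(z/R))\varrho_0(z/R')$, and let $c$ be the mean of $u$ on $\{R<r<2R\}$. As $R'\to\infty$, the contribution of $\{R'<r<2R'\}$ to the right hand side of \eqref{cac} tends to zero, since $\nabla u\in L^2$. Poincar\'e's inequality then gives $J(2R)\leq C(J(R)-J(2R))$. Hence $J(R)\leq CR^{-\beta}$ for some $\beta>0$.

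As $\nabla u$ is bounded, we also have $\int_{r>R}|\nabla u|^p\leq CR^{-\beta}$ for $p=2+\beta/2$. By Morrey's inequality, the oscillation of $u$ on $\{R\leq r\leq2R\}$ is at most $CR^{1-2/p-\beta/p}=CR^{-\beta/(2p)}$. Summing over dyadic annuli, we get $u-c=O(r^{-\alpha})$ for some $c<1/6$ and $\alpha>0$.

Let $c=0$. The function $u-3K*u^2$ tends to zero and its Fourier transform is supported at the origin, so it vanishes. Iterating \eqref{conv}, as in \cite[Section 3.1]{LWY}, we obtain $u=O(r^{-2})$. The same bound follows for the derivatives. Now $v=3(i\sqrt3)^{-1}\tilde K*u^2$ solves \eqref{sys}, and \eqref{conv} shows that $(u,v)$ is admissible.

Similarly $\phi=6K*(u\phi)$. Two applications of \eqref{conv} give $\phi=O(r^{-2})$, and we take $\dot v=6(i\sqrt3)^{-1}\tilde K*(u\phi)$.
\end{proof}

\subsection{The normalized wave function}

\begin{proposition}\label{wave}
An admissible pair has a unique normalized wave function $\psi$, and the convergence in the normalization is locally uniform in $\lambda\notin S$. The function $m=\psi/E$ is rational in $\lambda$ and equals $1$ at $\lambda=\infty$. Its poles lie in $S$, and their orders are bounded independently of $(x,y)$.
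\end{proposition}

\begin{proof}
Put $w=\omega(\lambda)$ and $Y=(\psi,\psi_x,\psi_{xx})^T$. Then \eqref{lax} becomes
\begin{equation}\label{flat}
Y_x=(A+Q_1)Y,\quad Y_t=(A^2+Q_2)Y,\quad A(w)=\begin{pmatrix}0&1&0\\0&0&1\\w&1/4&0\end{pmatrix}.
\end{equation}
The matrices $Q_1,Q_2$ are $O((1+r)^{-2})$ and do not depend on $w$. The only nonzero entries of $Q_1$ are in positions $(3,1)$ and $(3,2)$. By \eqref{sys} the system is compatible, so a solution along any line extends uniquely to the plane.

\emph{Step 1: an integral equation.} For $\lambda\notin S$, the roots $\lambda_1=\lambda,\lambda_2,\lambda_3$ of $\omega=w$ are distinct. Let $V$ be the matrix with columns $(1,\lambda_l,\lambda_l^2)^T$, and let $n=V^{-1}Y/E(\lambda)$. The normalization means that $n\to\mathbf e=(1,0,0)^T$. Along a line with unit direction $\nu$ and arclength $h$,
\[
n_l'=\mu_ln_l+(\tilde Qn)_l,\qquad\mu_l=(\lambda_l-\lambda)\nu_1+i\sqrt3(\lambda_l^2-\lambda^2)\nu_2,
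\]
where $\tilde Q=V^{-1}(\nu_1Q_1+i\sqrt3\nu_2Q_2)V$. Consider the equation
\begin{equation}\label{int}
n_l(h)=\delta_{l1}+\int_{\pm\infty}^he^{\mu_l(h-h')}(\tilde Qn)_l(h')\,dh'.
\end{equation}
The lower limit is $-\infty$ if $\re\mu_l<0$, and $+\infty$ otherwise. If $\int|\tilde Q|\leq1/2$ on the line, then \eqref{int} has a unique bounded solution, and $|n-\mathbf e|\leq2\int|\tilde Q|$. On a line at distance $d$ from the origin we have $\int|\tilde Q|\leq C/d$.

A normalized solution satisfies \eqref{int} on every line. This proves uniqueness. Using horizontal and vertical lines, we also get $|n-\mathbf e|\leq C/r$ for large $r$, locally uniformly in $\lambda$.

\emph{Step 2: existence.} For $l=2,3$, the linear form $\nu\mapsto\re\mu_l$ is not zero. Otherwise $\lambda_l-\lambda$ and $\lambda_l+\lambda$ would both be purely imaginary, whereas $\omega$ is injective on $i\R$. Choose $\nu$ with $\re\mu_2\neq0$ and $\re\mu_3\neq0$. Then the bounded solutions of \eqref{int} are exactly the bounded solutions of the differential equation which tend to $\mathbf e$ as $h\to+\infty$. As $h\to-\infty$, they tend to a multiple of $\mathbf e$.

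Solve \eqref{int} on one distant line and extend the solution to the plane. Let $c\,\mathbf e$ be its limit as $h\to-\infty$. Far from the origin, transport of $n$ along a segment of bounded length is close to a bounded diagonal matrix with first entry $1$. So in any strip parallel to $\nu$, $n$ tends uniformly to $\mathbf e$ at one end and to $c\,\mathbf e$ at the other. Hence $n$ solves \eqref{int} on every parallel line. On those at large distance $d$, on either side of the origin, we get $|n-\mathbf e|\leq C/d$. Thus $c=1$ and $n\to\mathbf e$ as $r\to\infty$. The same line and the same limits in \eqref{int} serve for all nearby $\lambda$, so $\psi$ is holomorphic in $\C\setminus S$.

\emph{Step 3: large $\lambda$.} The third column of $V^{-1}$ is $O(|\lambda|^{-2})$. So $\tilde Q=O(|\lambda|^{-1}(1+r)^{-2})$ on horizontal lines, and $m=n_1+n_2+n_3=1+O(1/\lambda)$.

\emph{Step 4: $\lambda$ near $\lambda_0\in S$.} Let $\delta=\min_{j\neq l}|\lambda_j-\lambda_l|$ and $w_0=\omega(\lambda_0)$. Then
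\[
|\lambda-\lambda_0|\leq C\delta,\qquad|w-w_0|\leq C\delta^2,\qquad|V^{-1}|\leq C/\delta.
\]
On the line $y=y_1:=C_1/\delta$, with $C_1$ large, Step 1 gives $|n|\leq2$. Since $\lambda_0$ is real, $E(\lambda)$ is bounded at $(0,y_1)$, and therefore so is $Y$. On the segment $x=0$, $0\leq y\leq y_1$, we have
\[
Y_y=\left(i\sqrt3A(w_0)^2+O((1+y)^{-2})\right)Y.
\]
The matrix $A(w_0)^2$ has real eigenvalues, with Jordan blocks of sizes two and one. In suitable constant coordinates, the unperturbed system reads $Y_1'=i\gamma Y_1+Y_2$, $Y_2'=i\gamma Y_2$, $Y_3'=i\gamma'Y_3$ with $\gamma,\gamma'$ real. So $\tilde Y=(Y_1/(1+y),Y_2,Y_3)$ satisfies
\[
\Big|\frac d{dy}|\tilde Y|^2\Big|\leq\frac C{1+y}|\tilde Y|^2.
\]
Hence $|Y(0,0)|\leq C\delta^{-M}\leq C|\lambda-\lambda_0|^{-M}$ for some $M$. Finally, $Y(x,y)$ is obtained from $Y(0,0)$ by a matrix which is entire in $w$. So $\lambda_0$ is a pole of order at most $M$.
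\end{proof}

\section{The spectral data and the classification}

\subsection{The structure of the poles}

Let $(u,v)$ be admissible. Take any sufficiently large $M$ and put $\Pi(\lambda)=\prod_{\mu\in S}(\lambda-\mu)^M$. By Proposition \ref{wave},
\[
\Pi\psi=TE,
\]
where $T$ is a monic differential operator in $x$ of order $4M$. Its coefficients tend to those of $\Pi(\partial)$ as $r\to\infty$. Equations \eqref{lax} give
\begin{equation}\label{tw}
LT=T\omega(\partial),\qquad(H-u)T=TH.
\end{equation}
Let $\mathcal C$ be the kernel of $T$ on the line $y=0$.

\begin{lemma}\label{ker}
(i) The elements of $\mathcal C$ are finite combinations of $x^je^{\mu x}$ with $\mu\in S$.

(ii) $\mathcal C$ determines $u$ in the whole plane.

(iii) If $\A=\C$, then $\mathcal C=\bigoplus_{\mu\in S}\mathcal C_\mu$, where $\mathcal C_\mu\subset e^{\mu x}\C[x]$ has dimension $M$.
\end{lemma}

\begin{proof}
(i) The space $\mathcal C$ is finite dimensional and invariant under $\omega(\partial)$. Let $f$ be an eigenvector whose eigenvalue $w$ is not in $\omega(S)$. Then $f=\sum c_le^{\lambda_lx}$ with $\omega(\lambda_l)=w$, and
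\[
0=Tf=\sum c_l\Pi(\lambda_l)\psi(x,0,\lambda_l).
\]
By the normalization, the Wronskian of the three functions $\psi(x,0,\lambda_l)$ is invertible. So $f=0$, a contradiction. Thus all eigenvalues lie in $\omega(S)$.

(ii) Extend $f\in\mathcal C$ to a solution of $Hf=0$ by replacing $x^je^{\mu x}$ with $\partial_\lambda^jE(\mu)$. By \eqref{tw}, $Tf$ is killed by $H-u$ and by a monic polynomial in $L$. So finitely many $x$-derivatives of $Tf$ satisfy a closed linear system of ODEs in $y$. They vanish at $y=0$, hence $Tf\equiv0$. Thus $\mathcal C$ determines the kernel of $T$ for every $y$. This determines $T$, and then $u$ by \eqref{tw}.

(iii) We use Perron's theorem (see \cite[Chapter IV]{Co}). It states that if the coefficients of a monic linear ODE converge as $x\to+\infty$, then the dimension of the space of solutions of exponential growth rate at most $\mu$ is the number of limiting characteristic roots with real part at most $\mu$. So the elements of $\mathcal C$ with all exponents at most $\mu$ form a space of dimension $M\cdot\#\{\nu\in S:\nu\leq\mu\}$. The same theorem at $-\infty$ gives dimension $M\cdot\#\{\nu\in S:\nu\geq\mu\}$ for exponents at least $\mu$. These two dimensions add up to $5M$, so the intersection $\mathcal C_\mu$ has dimension at least $M$. Since $\dim\mathcal C=4M$, the claim follows.
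\end{proof}

In the rest of this section $\A=\C$. For $\mu\in S$, let $\Lambda_\mu(u)$ be the span of the Laurent series of $\psi(x,0,\cdot)$ at $\mu$, $x\in\R$, closed in the $(\lambda-\mu)$-adic topology.

\begin{lemma}\label{loc}
The spaces $\Lambda_\mu(u)$, $\mu\in S$, determine $u$. We have $\Lambda_{\mu}(u)=\C[[\lambda-\mu]]$ for $\mu=\pm2\kappa$, and $\Lambda_\kappa(u)=\Lambda(k,a)$ for a unique $(k,a)$.
\end{lemma}

\begin{proof}
Identify $f=\sum c_jx^je^{\mu x}$ with the functional $F\mapsto\sum c_jF^{(j)}(\mu)$. Its value on $\Pi\psi(x,0,\cdot)$ is $Tf$. Hence $\Pi\Lambda_\mu(u)$ and $\mathcal C_\mu$ are annihilators of each other, and the first claim follows from Lemma \ref{ker}. Moreover, $\Pi\Lambda_\mu(u)$ is a closed subspace of codimension $M$ in $\C[[\lambda-\mu]]$, stable under multiplication by $\omega$.

At $\mu=\pm2\kappa$, the function $\omega-\omega(\mu)$ is a local coordinate. So this subspace is the ideal generated by $(\lambda-\mu)^M$.

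At $\mu=\kappa$ it is a module over $\C[[s^2]]$. Let $F$ be an element of least order $l$, and let $l+2k+1$ be the least order of the opposite parity. Every order from $l+2k$ on occurs, so the module is $F\Lambda_k$. Its codimension is $l+k=M$, so $F/\Pi$ has order $-k$. Write $s^k\lambda'(s)^{1/2}F/\Pi$ as an even unit times the exponential of an odd series. The even unit and the terms of order greater than $2k$ preserve $\Lambda_k$. Thus $\Lambda_\kappa(u)=\Lambda(k,a)$. Uniqueness is Lemma \ref{lat}.
\end{proof}

We call $(k,a)$ the \emph{spectral data} of $u$. By Proposition \ref{fam} and Lemma \ref{lat}, the spectral data of $u_{k,a}$ are $(k,a)$.

\begin{lemma}\label{dual}
If $u$ has spectral data $(k,a)$, then $\check u(x,y)=u(-x,-y)$ has spectral data $(k,-a)$.
\end{lemma}

\begin{proof}
Let $\check\psi$ be the wave function of $\check u$, and put $\psi^*(x,y,\lambda)=\check\psi(-x,-y,\lambda)$. Then $L^\dagger\psi^*=\omega(\lambda)\psi^*$, where $L^\dagger$ is the formal transpose of $L$. Work on $y=0$ and fix $w\notin\omega(S)$, with roots $\lambda_1,\lambda_2,\lambda_3$. The row vector
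\[
Y^*=\Big(\psi^*_{xx}+\Big(\frac32u-\frac14\Big)\psi^*,\,-\psi^*_x,\,\psi^*\Big)
\]
solves $Y^*_x=-Y^*(A+Q_1)$. So $Y^*(\lambda_j)Y(\lambda_l)$ does not depend on $x$. As $x\to\pm\infty$ it equals
\[
e^{(\lambda_l-\lambda_j)x}\left(\lambda_j^2+\lambda_j\lambda_l+\lambda_l^2-\tfrac14+o(1)\right).
\]
Using whichever end keeps the exponential bounded, we find $Y^*(\lambda_j)Y(\lambda_l)=\omega'(\lambda_l)\delta_{jl}$. Therefore
\[
\sum_{l=1}^3\frac{\psi(x,0,\lambda_l)\psi^*(x',0,\lambda_l)}{\omega'(\lambda_l)}
\]
is the $(1,3)$ entry of the transport matrix of \eqref{flat} from $x'$ to $x$, and so is entire in $w$.

Integrate it over a small circle around $\omega(\kappa)$. We find that the residues of $\psi\psi^*d\lambda$ at $\kappa$ and $-2\kappa$ add up to zero. The second residue vanishes by Lemma \ref{loc}. So $\Lambda_\kappa(\check u)$ annihilates $\Lambda(k,a)$, and Lemma \ref{lat} applies.
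\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The converse part was proved in Section 2. By Proposition \ref{decay}, $u$ has a limit $c<1/6$. The function $b^{-1}(u(x/\sqrt b,y/b)-c)$ again solves \eqref{B}, so we may assume $c=0$. Then $(u,v)$ is admissible. Let $(k,a)$ be its spectral data.

Since $u$ is real and $v$ is purely imaginary, $\bar L=-L^\dagger$. Hence $\overline{\psi(-x,-y,-\bar\lambda)}$ is a normalized wave function of $\check u$, and by uniqueness it equals $\check\psi$. So $\Lambda_{-\kappa}(u)$ is determined by $\Lambda_\kappa(\check u)=\Lambda(k,-a)$. Thus for a real solution, all four spaces $\Lambda_\mu(u)$ are determined by $(k,a)$. The real solution $u_{k,a}$ has the same spectral data, so $u=u_{k,a}$ by Lemma \ref{loc}. The triple $(c,k,a)$ is unique because it is determined by $u$.
\end{proof}

\subsection{Polynomial and even solutions}

\begin{proof}[Proof of Theorem \ref{T2}]
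The first identity follows from Lemma \ref{dual} and Theorem \ref{T1}. The second follows from \eqref{tau}, since $f_j(x,-y;a)=\overline{f_j(x,y;\bar a)}$. So $u_{k,a}$ is even in both variables if and only if $a=0$. A polynomial whose top part is a multiple of $r^{2n}$ is determined by $\partial^2\ln\tau$ up to a constant factor. Hence the same criterion holds for $\tau_{k,a}$.

Dividing \eqref{bil} by $\tau^2$ gives $u_{xx}+3u^2-u=2\partial_y^2\ln\tau$. The $x$-derivative of this equation is the second equation of \eqref{sys} for $v=2\partial\partial_t\ln\tau$. So $\tau_{k,a}$ solves \eqref{bil}, as both sides decay.

Now let $\tau\neq0$ be any real polynomial solution of \eqref{bil}. It may a priori have real zeros. Its top homogeneous part $\tau_0$ satisfies $\Delta\ln|\tau_0|=0$, so it is a multiple of $r^{2n}$ (see \cite[Section 4.2]{LWY}). Thus $(u,v)$ solves \eqref{sys} and satisfies the admissibility bounds in some region $r>R_0$.

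We claim that the solutions of \eqref{lax} are single valued on $\C^2\setminus\{\tau=0\}$. It suffices to consider a small loop around a generic point of the curve $\tau=0$, where the curve is a graph $x=\eta(y)$. The most singular terms of \eqref{B} force $u=-2(x-\eta)^{-2}+O(1)$. So $L-w$ has a regular singularity with exponents $-1,1,3$. If the local monodromy were nontrivial, some solution would contain logarithms. The coefficient of the highest power of the logarithm would be a meromorphic solution of \eqref{lax} vanishing on the curve to order $p=1$ or $p=3$. But $H\psi=u\psi$ requires $p(p-1)=2$. This proves the claim.

The proof of Proposition \ref{wave} now works in $r>R_0$. In Step 2, only the ends of the lines meeting the disc are used. Step 3 applies for $|y|>R_0$, and in Step 4 we stop at $y=R_0+1$. So $\psi/E$ is rational in $\lambda$ for $|y|>R_0$. The arguments of Section 4.1 apply on the line $y=R_0+1$ in place of $y=0$, with $\partial_\lambda^jE(\mu)$ in place of $x^je^{\mu x}$. They give $u=u_{k,a}$ for $y>R_0$. Hence $\tau$ is a multiple of $\tau_{k,a}$.
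\end{proof}

\section{Nondegeneracy}

The following lemma will be used here and again in Section 6.

\begin{lemma}\label{bes}
Let $B$ be a polynomial in $1/X$ with constant term $1$. Suppose that $f=B(X)e^X$ solves $f''=(1+k(k+1)X^{-2})f$, and write $f^2=\sum F_pX^p$. If $p\geq1$ and $F_p=0$, then $p\in\{2,4,\dots,2k\}$.
\end{lemma}

\begin{proof}
With $W=1+k(k+1)X^{-2}$, the function $F=f^2$ solves $F'''=4WF'+2W'F$. This means that
\[
(p-1)(p-2k-2)(p+2k)F_p=4(p-2)F_{p-2}.
\]
If $F_p=0$ for some $p\geq1$ outside the stated set, then $F_{p+2j}=0$ for all $j\geq0$. So one of $F(X)\pm F(-X)$ is a Laurent polynomial. This is impossible, because $F(X)\sim e^{2X}$ as $X\to+\infty$, while $F(-X)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(i)]
The derivatives of $u_{k,a}$ with respect to the parameters solve \eqref{lin} and decay. Suppose that the derivative in a direction $\dot a$ vanishes. Then the derivative $\dot\psi$ of the wave function solves \eqref{lax}, and $\psi+\dot\psi$ is normalized by Proposition \ref{fam}. So $\dot\psi=0$. Differentiating the condition $\psi\in\Lambda(k,a)$ gives $\dot a(s)\Lambda(k,a)\subset\Lambda(k,a)$. Thus $\dot a(s)\in\Lambda_k$, which means $\dot a=0$. It remains to show that the complex dimension of the space of solutions is at most $2k$.

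Let $\phi\neq0$ be a solution. By Propositions \ref{decay} and \ref{wave}, $u+\varepsilon\phi$ has a wave function $(m+\varepsilon\dot m)E$, and $\dot m$ depends linearly on $\phi$. From now on we set $y=0$. Then
\[
\dot m=\sum_{\mu\in S}\sum_{j=1}^M\frac{\dot m_{\mu,j}(x)}{(\lambda-\mu)^j},\qquad\dot m_{\mu,j}(x)\to0\quad\text{as }x\to\pm\infty.
\]
By Lemma \ref{ker}(ii), $\dot m\neq0$.

\emph{Step 1: the $\dot m_{\mu,j}$ are rational.} Let $T+\varepsilon\dot T$ be the operator of Section 4.1. The coefficients of $T$ are rational in $x$. Take a basis $F_i$ of $\ker T$ consisting of elements of the spaces $\mathcal C_\mu$, and solve $T\dot F_i=-\dot TF_i$. By Lemma \ref{ker}(i), the $\dot F_i$ are exponential polynomials with real exponents. Now regard these equations as a linear system for the coefficients of $\dot T$. By Cramer's rule, each coefficient is a finite sum of real exponentials times rational functions. It tends to zero at both ends of the line, so it is rational.

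\emph{Step 2: the equations.} Let $\mathcal M=\partial^3+3\lambda\partial^2+\omega'(\lambda)\partial+\frac32u(\partial+\lambda)+q$. Then
\begin{equation}\label{meq}
\mathcal Mm=0,\qquad\mathcal M\dot m=-\frac32\phi(\partial+\lambda)m-\dot qm,
\end{equation}
where $\dot q=\frac34(\phi_x+\dot v)$. Since the top part of $\tau_{k,a}$ is a multiple of $r^{2N}$, on $y=0$ we have
\[
u=-2k(k+1)x^{-2}+O(x^{-3}),\qquad q=O(x^{-3}).
\]
At $\mu=\pm2\kappa$ the function $m$ is regular. If $\dot m$ had a pole there, its leading coefficient would be a decaying rational function killed by $\mathcal M|_{\lambda=\mu}$. This is impossible, because the term $\omega'(\mu)\partial$ dominates at infinity. So only $\mu=\pm\kappa$ occur.

\emph{Step 3: a scaling limit.} Let $d=\max_{\mu,j}(\deg\dot m_{\mu,j}+j)$, where the degree of a rational function is its order of growth at infinity. For $\mu=\pm\kappa$, as $R\to\infty$,
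\[
R^{-d}\dot m(RX,\mu+\sigma/R)\to\beta_\mu=\sum_{j\geq1}c_{\mu,j}X^{d-j}\sigma^{-j}.
\]
The opposite pole does not contribute to this limit. The two functions $\beta_{\pm\kappa}$ are not both zero. Since the $\dot m_{\mu,j}$ decay, $c_{\mu,j}=0$ for $j\leq d$. Under the same scaling, $R^2\mathcal M/(3\mu)$ tends to
\[
\mathcal D=\partial_X^2+2\sigma\partial_X-k(k+1)X^{-2}.
\]
We note that
\begin{equation}\label{inj}
\mathcal D\beta_\mu=0\quad\text{implies}\quad\beta_\mu=0.
\end{equation}
Indeed, let $j$ be the least index with $c_{\mu,j}\neq0$. The coefficient of $\sigma^{1-j}$ gives $(d-j)c_{\mu,j}=0$, whereas $j>d$.

These remarks also apply to $m-1$, which satisfies $\mathcal M(m-1)=-\frac32u\lambda-q$. If its exponent $d$ were positive, the limit equation would be homogeneous, contradicting \eqref{inj}. Hence $m(RX,\mu+\sigma/R)\to B_\mu(X\sigma)$, where $\mathcal D[B_\mu(X\sigma)]=0$. So $B_\mu$ is as in Lemma \ref{bes}.

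Return to $\dot m$. The coefficients of its expansion at $\lambda=\infty$ have degree at most $d-1$. The terms of order $\lambda$ and $1$ in \eqref{meq} then show that $\phi$ and $\dot q$ are rational of degree at most $d-2$. Let $\gamma_\mu$ be the coefficient of $x^{d-2}$ in the expansion of $\phi/2+\dot q/(3\mu)$ at infinity. The limit of \eqref{meq} is
\begin{equation}\label{lim}
\mathcal D\beta_\mu=-\gamma_\mu X^{d-2}B_\mu(X\sigma).
\end{equation}
By \eqref{inj}, $\gamma_\mu\neq0$ for some $\mu$. The coefficient of $\sigma^0$ in \eqref{lim} gives $2(d-1)c_{\mu,1}=-\gamma_\mu$. So $c_{\mu,1}\neq0$, and $d\leq0$.

\emph{Step 4: counting.} Put $\sigma=1$, $f=B_\mu e^X$ and $\tilde f=\beta_\mu e^X$. Then \eqref{lim} gives
\[
(f\tilde f'-f'\tilde f)'=-\gamma_\mu X^{d-2}f^2.
\]
The left hand side has no residue at $X=0$, so $F_{1-d}=0$. By Lemma \ref{bes}, $d$ is one of the $k$ numbers $-1,-3,\dots,1-2k$. On the space of solutions with exponent at most $d$, the map $\phi\mapsto(\gamma_\kappa,\gamma_{-\kappa})$ is linear, and its kernel consists of solutions with smaller exponent. So the total dimension is at most $2k$.
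\end{proof}

\section{The Morse index}

Write $Q_u(g)=(\mathbf A_ug,g)_{\mathcal E}$ with $\mathbf A_u=1-\mathbf B_u$. Then $\|\mathbf B_u\|\leq6\|u\|_\infty$. The operator $\mathbf B_u$ is compact, since $u$ and the symbol of $K$ tend to zero at infinity. The differential operator associated with $Q_u$ is
\[
\mathcal Ag=g_{xxxx}-\Delta g+6(ug_x)_x.
\]
The function $G=2\partial\ln\tau_{k,a}$ satisfies $G_{xxxx}-\Delta G+3(G_x^2)_x=0$. So its derivatives with respect to $x$, $y$ and $a$ lie in $\ker\mathbf A_u$. Conversely, if $g\in\ker\mathbf A_u$, then $\phi=g_x$ solves \eqref{lin} and $\phi=6K*(u\phi)$. As $K$ and $u\phi$ lie in $L^2$, $\phi$ is continuous and tends to zero. By Theorem \ref{T3}(i), $\dim\ker\mathbf A_u=2k$ for all $a$.

The map $a\mapsto u_{k,a}$ is continuous into $L^\infty$. Therefore the Morse index does not depend on $a\in\C^k$.

\subsection{Splitting into lumps}

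Let $k\geq2$ and $\alpha=(0,-4/3,0,\dots,0)$. Then $\theta(z)=\theta(z;\alpha)$ is a multiple of the $k$-th Yablonskii-Vorob'ev polynomial \cite{KO}, whose zeros $\zeta_1,\dots,\zeta_N$ are simple \cite{FOU}. We take $a_j=R^{2j-1}\alpha_j$ and let $R\to\infty$. Put
\[
u=u_{k,a},\qquad z_j=R\zeta_j,\qquad\rho(z)=1+\min_j|z-z_j|.
\]

\begin{lemma}\label{split}
(i) $|\nabla^nG|\leq C_n\rho^{-1-n}$, uniformly for large $R$.

(ii) $u(z_j+\cdot)\to U(\cdot-w_j)$ in $C^\infty_{loc}$ for some $w_j\in\C$.

(iii) $RG(Rz)\to4\re\sum_l(z-\zeta_l)^{-1}$ in $C^\infty_{loc}$ away from the $\zeta_l$.
\end{lemma}

\begin{proof}
The function $\tilde W_I(z)=\Gamma(0)^{-k}R^{\langle I\rangle-N}W_I(Rz)$ is a polynomial in $x,y,1/R$, of degree at most $N-\langle I\rangle$ in $(x,y)$. Moreover,
\[
\tilde W_{I_0}=\theta+O\left(R^{-1}(1+r)^{N-1}\right),\qquad\tilde W_{I_1}=\partial\tilde W_{I_0}.
\]
With \eqref{CB}, this gives (iii).

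By \eqref{CB}, $\tau_{k,a}$ is comparable to $|\mathbf W|^2$, where $\mathbf W=(W_I)_I$. Since the zeros of $\theta$ are simple, for $z$ in a bounded set we have
\[
|\mathbf W(Rz)|\geq cR^N\left(|\tilde W_{I_0}|+R^{-1}|\tilde W_{I_1}|\right)\geq c'R^{N-1}\rho(Rz).
\]
For large $|z|$ we have $|\mathbf W(Rz)|\geq c|Rz|^N$. On the other hand, $|\nabla^n\mathbf W|(Rz)\leq C(R+R|z|)^{N-n}$. Hence $|\nabla^n\mathbf W|\leq C\rho^{-n}|\mathbf W|$, which proves (i).

At the point $z_j+w$, the functions $\Gamma(0)^{-k}R^{1-N}W_I$ converge to $\theta'(\zeta_j)(w+\text{const})$ for $I=I_0$, to $\theta'(\zeta_j)$ for $I=I_1$, and to zero otherwise. So $R^{2-2N}\tau_{k,a}$ converges to a multiple of $|w-w_j|^2+d_j$ with $d_j>0$. The limit solves \eqref{bil}, which forces $d_j=3$. This proves (ii).
\end{proof}

We use the theorem of Liu-Wei \cite{LW} that $\mathbf A_U$ has exactly one negative eigenvalue. Its kernel has dimension two. Choose $\delta>0$ so that $0$ is the only point of its spectrum in $[-2\delta,2\delta]$.

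By Lemma \ref{split}, $u-\sum_jU(\cdot-z_j-w_j)\to0$ uniformly. The operator $\mathbf B_U$ is a norm limit of finite rank operators, and translates of fixed elements of $\mathcal E$ by diverging vectors are asymptotically orthogonal. So the nonzero eigenvalues of $\mathbf B_u$ converge to those of $N$ copies of $\mathbf B_U$. Thus, for large $R$,
\begin{equation}\label{count}
\mathbf A_u\text{ has }N\text{ eigenvalues below }-\delta\text{ and }2N\text{ eigenvalues in }[-\delta,\delta].
\end{equation}

\subsection{The small eigenvalues}

Their signs are governed by the complex quadratic form
\[
\mathfrak h(c)=\sum_{j<l}\frac{(c_j-c_l)^2}{(\zeta_j-\zeta_l)^4},\qquad c\in\C^N.
\]

\begin{lemma}\label{rank}
The rank of $\mathfrak h$ is at least $N-k$.
\end{lemma}

\begin{proof}
We linearize the trivial monodromy condition of \cite{DG}. Since $p_n''=p_{n-2}$, Crum's formula (see \cite{AM}) shows that
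\[
\psi_0(z,\sigma)=\frac{\operatorname{Wr}(p_1,p_3,\dots,p_{2k-1},e^{\sigma z})}{\sigma^k\theta(z)}
\]
solves $\psi_0''+V\psi_0=\sigma^2\psi_0$, where $V=-2\sum_l(z-\zeta_l)^{-2}$. With $w=z-\zeta_j$, write
\[
\psi_0=\sum_{n\geq-1}A_nw^n,\qquad V=-2w^{-2}+\sum_{n\geq0}V_nw^n.
\]
The equation gives
\[
A_0=0,\qquad2A_1=(V_0-\sigma^2)A_{-1},\qquad4A_3=-(V_0-\sigma^2)A_1-V_2A_{-1}.
\]
So $\psi_0^2$ has no $w^{-1}$ term, and its $w^2$ coefficient is
\[
2A_{-1}A_3+A_1^2=-\frac12V_2A_{-1}^2=3A_{-1}^2\sum_{l\neq j}(\zeta_j-\zeta_l)^{-4}.
\]
For $\Phi=\sum_lc_l(z-\zeta_l)^{-3}$, we obtain
\[
\operatorname{Res}_{z=\zeta_j}\Phi\psi_0^2=3A_{-1}^2\sum_{l\neq j}\frac{c_j-c_l}{(\zeta_j-\zeta_l)^4}.
\]

Let $c\neq0$ lie in the kernel of $\mathfrak h$. Then all these residues vanish, so $\oint_{|z|=1/\sigma}\Phi\psi_0^2dz=0$ for small $\sigma>0$. At infinity, $\Phi\sim\gamma z^{-n}$ with $\gamma\neq0$ and $n\geq3$. The coefficient of $\sigma^{-j}$ in $e^{-\sigma z}\psi_0$ is $O(z^{-j})$. So as $\sigma\to0$, $\psi_0(X/\sigma,\sigma)$ converges to a function $B(X)e^X$ as in Lemma \ref{bes}. Passing to the limit in the integral gives $F_{n-1}=0$. Thus $n$ takes at most $k$ values, and the kernel has dimension at most $k$.
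\end{proof}

\begin{lemma}\label{test}
There are real linear maps $\C^N\ni c\mapsto g_c\in\mathcal E$ such that, uniformly for $|c|=1$ as $R\to\infty$, the norm $\|g_c\|$ is bounded below, $\|\mathbf A_ug_c\|=o(R^{-2})$, and
\[
Q_u(g_c)=72\Big(\int U^2\Big)R^{-4}\re\mathfrak h(c)+o(R^{-4}).
\]
\end{lemma}

\begin{proof}
Regard $c_j$ as a vector in $\R^2$. Define
\[
G^\infty=4\re\sum_l\frac1{z-z_l},\qquad D_c=-4\re\sum_l\frac{c_l}{(z-z_l)^2},
\]
\[
h_j=D_c-c_j\cdot\nabla G^\infty=-4\re\sum_{l\neq j}\frac{c_l-c_j}{(z-z_l)^2}.
\]
Let $\chi_j=\varrho_0((z-z_j)/(\epsilon_0R))$, with $\varrho_0$ as in Section 3.1 and $\epsilon_0>0$ fixed so that the supports are disjoint. Put
\[
h=\sum\chi_jh_j+\Big(1-\sum\chi_j\Big)D_c,\qquad g_c=h+\sum\chi_j\,c_j\cdot\nabla G.
\]
Then $|\nabla^nh|\leq C(R+r)^{-2-n}$ and $|g_c|\leq C\rho^{-2}$. The lower bound for $\|g_c\|$ follows from Lemma \ref{split}(ii). Define $e$ by
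\[
\mathcal Ag_c=h_{xxxx}+6(uh_x)_x+e.
\]
We have $\mathcal A(c_j\cdot\nabla G)=0$, and $h_j$ and $D_c$ are harmonic where they are used. So $e$ vanishes outside the annuli $\epsilon_0R\leq|z-z_j|\leq2\epsilon_0R$. On the $j$-th annulus, $g_c=D_c+\chi_jc_j\cdot\nabla(G-G^\infty)$. There Lemma \ref{split} gives
\[
e=-\Delta\left(\chi_jc_j\cdot\nabla(G-G^\infty)\right)+O(R^{-6})=o(R^{-4}).
\]
Also $\int e=0$, because $e$ is the divergence of a field which is $O(r^{-3})$ at infinity. By Poincar\'e's inequality on a disc of radius $CR$, the norm of $e$ in $\mathcal E^*$ is at most $CR\|e\|_{L^2}=o(R^{-2})$. The other two terms have norm at most $\|h_{xxx}\|_{L^2}+6\|u\|_{L^2}\|h_x\|_\infty=O(R^{-3})$. This proves $\|\mathbf A_ug_c\|=o(R^{-2})$.

Next we pair $\mathcal Ag_c$ with $g_c$. We have $\int eg_c=o(R^{-4})$ and $\int h_{xxxx}g_c=O(R^{-6}\ln R)$. Moreover, $\partial g_c=\sum\chi_jc_j\cdot\nabla u+O((R+r)^{-3})$. Hence
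\begin{align*}
Q_u(g_c)&=-6\sum_j\int\chi_jh_x\,u\,c_j\cdot\nabla u+o(R^{-4})\\
&=3\sum_j\int u^2\,c_j\cdot\nabla(\chi_jh_x)+o(R^{-4})\\
&=3\Big(\int U^2\Big)\sum_j(c_j\cdot\nabla\partial h_j)(z_j)+o(R^{-4}).
\end{align*}
The last step uses Lemma \ref{split} and dominated convergence. Finally,
\[
\sum_j(c_j\cdot\nabla\partial h_j)(z_j)=-24\re\sum_j\sum_{l\neq j}\frac{c_j(c_l-c_j)}{(z_j-z_l)^4}=24R^{-4}\re\mathfrak h(c).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
The case $k=0$ is trivial, and $k=1$ is \cite{LW}. Let $k\geq2$, and let $\mathbf P$ be the spectral projection of $\mathbf A_u$ for $[-\delta,\delta]$. By Lemma \ref{test}, for $|c|=1$,
\[
\|(1-\mathbf P)g_c\|\leq\delta^{-1}\|\mathbf A_ug_c\|=o(R^{-2}),
\]
\[
|Q_u((1-\mathbf P)g_c)|\leq\delta^{-1}\|\mathbf A_ug_c\|^2=o(R^{-4}).
\]
So for large $R$, the map $c\mapsto\mathbf Pg_c$ is an isomorphism onto the $2N$-dimensional range of $\mathbf P$. Moreover, $R^4Q_u(\mathbf Pg_c)$ converges to a positive multiple of $\re\mathfrak h(c)$.

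The real part of a complex quadratic form of rank $n$ has $n$ positive and $n$ negative directions. By Lemma \ref{rank}, at least $N-k$ of the $2N$ small eigenvalues are positive, and at least $N-k$ are negative. Another $2k$ of them are zero. These numbers add up to $2N$, so exactly $N-k$ are negative. By \eqref{count}, the Morse index is
\[
N+(N-k)=k(k+1)-k=k^2.
\]
Since the index does not depend on $a$, the proof is complete.
\end{proof}

\end{document}
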